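\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{ass}{Assumption}[section]
\newtheorem{remark}{Remark}[section]

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\cA{{\mathcal A}}
\def\cH{{\mathcal H}}
\def\dist{\mathop{\mathrm{dist}}\nolimits}
\def\Tr{\mathop{\mathrm{Tr}}\nolimits}
\numberwithin{equation}{section}

\begin{document}
\title[Rigidity of the contact line]{Rigidity of the contact line for the two-dimensional $\nabla\phi$ interface model with strong pinning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $\nabla\phi$ interface which is attracted by a substrate and lifted at one side of its domain detaches along a free boundary, the contact line. This paper studies the microscopic shape of that line for the Gaussian model with $\delta$-pinning in two dimensions. We prove that it is rigid when the pinning is strong: uniformly in the size of the system, all but a small fraction of it lies on one lattice line. As a consequence, this two-dimensional nearest-neighbor model has Gibbs measures of Dobrushin type, with a localized one-dimensional interface and linearly growing heights. The proof combines Gaussian domination along the line with a multiscale analysis of the conditional mean of the field.
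\end{abstract}
\maketitle

\section{Introduction}
We consider the Gaussian $\nabla\phi$ interface model with $\delta$-pinning on the square lattice. It describes a membrane, or the surface of a liquid film, which gains energy by touching a flat substrate.

A configuration consists of heights $\phi(x)\in\R$, where $x=(t,y)$ ranges over a part $\Lambda$ of the lattice. Its weight is
\begin{equation}\label{weight}
 e^{-H(\phi)}\prod_{x\in\Lambda}\bigl(d\phi(x)+\varepsilon\delta_0(d\phi(x))\bigr),
 \qquad
 H(\phi)=\frac12\sum_{\{x,x'\}:\,|x-x'|=1}\bigl(\phi(x)-\phi(x')\bigr)^2,
\end{equation}
where $\varepsilon>0$ is the strength of the pinning. Suppose that the heights are fixed to be zero on the left side of a domain of size $N$, and of order $N$ on the right side. For large $\varepsilon$ the field sticks to the substrate on the left and rises linearly on the right. The two regions meet along the contact line. The aim of this paper is to decide whether this line fluctuates without bound as $N\to\infty$.

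With zero boundary condition the model is well understood. Arbitrarily weak pinning localizes the heights and produces a mass, see \cite{DMRR92,DV00,IV00,BV01}. For macroscopic boundary data, Funaki and Sakagawa \cite{FS04} derived free boundary problems from large deviation principles for fields with self-potentials. The scaling limit under $\delta$-pinning was studied further in \cite{BFO09} for one dimension, and in \cite{BCF15} for cylinders of dimension at least three. To our knowledge, no result describes the free boundary of the two-dimensional model on the lattice scale.

Experience with other planar models suggests that the line is rough. Rigid interfaces exist for the Ising model in three dimensions \cite{D72}. In two dimensions the Ising interface is delocalized \cite{G72}, and every Gibbs measure is translation invariant \cite{A80,H81}. Interface states are also absent for the planar Potts model below its critical temperature \cite{CDIV14}, for a large class of planar models with finitely many spin values at low temperature \cite{DS85}, and for planar Ising models with isotropic long-range interaction \cite{CELR18}.

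We show that the contact line behaves differently: it is rigid for large $\varepsilon$. The heuristic reason goes back to Joanny and de Gennes \cite{JG84}. A displacement of the line deforms the whole detached part of the surface. If the contact slope is $m$, then moving a piece of length $r$ by one lattice unit costs an energy of order $m^2\log r$. The line therefore resembles a one-dimensional integer-valued chain with $1/r^2$ interaction. This is the borderline decay for an ordered phase, see \cite{FS82,FZ91}, and \cite{DGT24} for a renormalization proof in the case of percolation and Potts models. A deterministic effect of the lattice on the same type of free boundary was found by Feldman and Smart \cite{FS19}.

The results on chains cannot be applied here. The effective interaction of the line is not a pair interaction, and the pinned set has overhangs, holes and islands. We do not try to compute this interaction. Instead we use the Gaussian domination of Fr\"ohlich, Simon and Spencer \cite{FSS76}, in the direction of the line only. On its own, this inequality allows logarithmic fluctuations. We combine it with two facts: the conditional mean of the field is harmonic off the pinned set, and the position of the line is an integer. A step of the line then forces a large deviation at every scale up to its distance from the other defects. These deviations are organized by a scheme of good and bad boxes, of the kind used in \cite{DK89} for Anderson localization.

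The paper is organized as follows. Section~2 contains the precise setting and the main result. In Section~3 we prove Gaussian domination and state a flatness estimate, Theorem~\ref{flat}, which holds for every $\varepsilon$. In Section~4 we establish a priori bounds and deduce the main result. Section~5 is devoted to the proof of Theorem~\ref{flat}.

\section{Model and main result}
\subsection{Model}
Let $\Z_N=\Z/N\Z$ and $\Lambda_N=\{1,\dots,N-1\}\times\Z_N$. For $m>0$ we impose the boundary condition
\begin{equation}\label{bc}
 \phi(0,y)=0,\qquad \phi(N,y)=mN,\qquad y\in\Z_N .
\end{equation}
We denote by $\mu_N$ the probability measure proportional to \eqref{weight} with $\Lambda=\Lambda_N$, where $H$ is summed over the bonds of $\{0,\dots,N\}\times\Z_N$. Its normalizing constant is $Z_N$ and its expectation is $E$. It is invariant under vertical shifts, that is, shifts of $y$.

The pinned set and the contact line are
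\[
 \cA=\{x\in\Lambda_N;\ \phi(x)=0\},\qquad
 \zeta(y)=\sup\{t;\ \phi(t,y)=0\}.
\]
Thus $0\le\zeta(y)\le N-1$. We put $\zeta_{\max}=\max_y\zeta(y)$.

\subsection{Notations}
We call $t$ the column and $y$ the row of the site $(t,y)$. For two rows, $|y-y'|$ is their distance in $\Z_N$. The graph distance between sites is denoted by $\dist$. For functions on sites we write $\langle f,g\rangle=\sum_xf(x)g(x)$ and $\|f\|^2=\langle f,f\rangle$. The letters $c,C$ denote absolute positive constants, unless stated otherwise.

For a finite set $\Delta\subset\Z^2$, let $\gamma_\Delta(\cdot\,|\phi)$ be the probability measure proportional to \eqref{weight} with $\Lambda=\Delta$. Here $H$ is summed over the bonds which touch $\Delta$, and the heights outside $\Delta$ are those of $\phi$. A probability measure $\mu$ on $\R^{\Z^2}$ is a Gibbs measure if $\mu\gamma_\Delta=\mu$ for every finite $\Delta$. On $\R^{\Z^2}$ we define $\zeta(y)\in\Z\cup\{\pm\infty\}$ by the same formula as above.

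\subsection{Assumption on the parameters}
Let $m_0\ge2$ and $c_0>0$ be the absolute constants of Theorem~\ref{flat} below. They satisfy $c_0m_0^2\ge2$.

\begin{ass}\label{ass}
The parameters satisfy $m\ge m_0$ and $\log\varepsilon\ge20m^2$.
\end{ass}

The first condition makes steps of the line expensive. The second one keeps the line away from the left boundary. We set
\[
 \alpha=c_0m^2,\qquad \kappa=\frac{m^2}{8\log\varepsilon}.
\]

\subsection{Main result}
\begin{theorem}\label{main}
Suppose that Assumption~\ref{ass} holds.
\begin{enumerate}
\item With $\mu_N$-probability tending to one, there is an integer $k_*$ in $[N/3,(1-\kappa)N]$ such that
\[
 \#\{y\in\Z_N;\ \zeta(y)\ne k_*\}\le2^{-\alpha}N .
\]
In particular,
\[
 \limsup_{N\to\infty}\ \max_{y,y'\in\Z_N}\mu_N\bigl(\zeta(y)\ne\zeta(y')\bigr)\le2^{1-\alpha}.
\]
\item There is a Gibbs measure $\mu$ on $\R^{\Z^2}$, invariant under vertical shifts, such that for all $y\in\Z$ and $r\ge0$,
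\begin{equation}\label{gibbs-line}
 \mu(\zeta(y)=0)\ge1-2^{-\alpha},\qquad \mu(\zeta(y)>r)\le(2+r)^{-\alpha}.
\end{equation}
It satisfies $E^\mu|\phi(t,y)|\le C_{m,\varepsilon}(1+|t|)$. Its horizontal translates are pairwise distinct Gibbs measures.
\end{enumerate}
\end{theorem}

\begin{remark}
The Gibbs specification does not involve $m$. Part (2) therefore applies to every $\varepsilon\ge\exp(20m_0^2)$. Taking $m^2=(\log\varepsilon)/20$, we get $\mu(\zeta(y)\ne0)\le\varepsilon^{-c}$.
\end{remark}

\begin{remark}
The heights are unbounded, so there is no conflict with \cite{DS85}. We do not treat weak pinning. By analogy with the discrete Gaussian chain \cite{KH82,FZ91}, one expects the line to be logarithmically rough for small $\varepsilon$.
\end{remark}

\section{Gaussian domination and estimate for the contact line}
The results of this section hold for every $\varepsilon>0$.

\subsection{Conditional mean and flatness}
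Given $\cA$, the field is Gaussian. We write its mean as $mU$. Put $\cA_0=\cA\cup(\{0\}\times\Z_N)$. The function $U$ vanishes on $\cA_0$, equals $N$ on column $N$, and is harmonic on $\Lambda_N\setminus\cA$. Hence it is nonnegative, and subharmonic on $\Lambda_N$. The conditional variance of $\phi(x)$ is an effective resistance, which gives
\begin{equation}\label{var}
 \mathrm{Var}(\phi(x)\,|\,\cA)\le\dist(x,\cA_0).
\end{equation}
We extend $U$ by $0$ for $t\le0$ and by $N$ for $t\ge N$. Its vertical gradient
\[
 g(t,y)=U(t,y+1)-U(t,y)
\]
vanishes outside $\Lambda_N$. We measure the defect of the row $y$ relative to a column $k$ by
\[
 D_k(y)=\max\bigl\{\zeta(y)-k,\ U(k,y),\ \dist((k,y),\cA_0)\bigr\}.
\]
Note that $D_k(y)=0$ if and only if $\zeta(y)=k$.

\begin{theorem}\label{flat}
There are absolute constants $m_0\ge2$, $c_0>0$ and $N_0$, with $c_0m_0^2\ge2$, for which the following holds. Let $m\ge m_0$, $N\ge N_0$ and $\varepsilon>0$. With $\mu_N$-probability at least $1-1/N$, either $\zeta_{\max}>N-N^{0.98}$, or there is an integer $k_*\in[\zeta_{\max}-N^{0.6},\zeta_{\max}]$ such that
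\begin{equation}\label{tail}
 \#\{y;\ D_{k_*}(y)>r\}\le(2+r)^{-c_0m^2}N\qquad\text{for all }r\ge0 .
\end{equation}
\end{theorem}

The proof is given in Section~\ref{sec-flat}. Its only probabilistic input is the next proposition.

\subsection{Gaussian domination}
The following inequality and its proof are those of \cite{FSS76}. We give the argument because we apply it in one direction only.

\begin{prop}\label{GD}
For every finitely supported $f:\Z\times\Z_N\to\R$,
\[
 E\bigl[\exp(m\langle f,g\rangle)\bigr]\le\exp(\|f\|^2/2).
\]
\end{prop}
\begin{proof}
We may assume that $f$ is supported in $\Lambda_N$. On the space of row configurations $\xi\in\R^{N-1}$, with $\xi_0=0$ and $\xi_N=mN$, consider the finite measure
\[
 \lambda(d\xi)=\exp\Bigl(-\frac12\sum_{t=0}^{N-1}(\xi_{t+1}-\xi_t)^2\Bigr)\prod_{t=1}^{N-1}\bigl(d\xi_t+\varepsilon\delta_0(d\xi_t)\bigr).
\]
Let $\nu$ be the standard Gaussian measure on $\R^{N-1}$, and let $B:L^2(\nu)\to L^2(\lambda)$ be the Hilbert--Schmidt operator with kernel $e^{ip\cdot\xi}$. The operator on $L^2(\lambda)$ with kernel $\exp(-|\xi'-\xi-a|^2/2)$ equals $BM_aB^*$, where $M_a$ is the unitary operator of multiplication by $e^{-ip\cdot a}$.

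Let $\nabla_2\phi(t,y)=\phi(t,y+1)-\phi(t,y)$. H\"older's inequality for Schatten norms gives
\[
 Z_NE\Bigl[e^{\langle f,\nabla_2\phi\rangle-\|f\|^2/2}\Bigr]
 =\Tr\prod_{y}BM_{f(\cdot,y)}B^*\le\Tr(BB^*)^N=Z_N .
\]
Since $E[\nabla_2\phi\,|\,\cA]=mg$, Jensen's inequality finishes the proof.
\end{proof}

We shall need to multiply the probabilities of events which concern disjoint regions. Let $S\subset\Z\times\Z_N$. We call an event \emph{$p$-rare in $S$} if there is a finite family $\mathcal F$ of functions with finite support in $S$ such that the event is contained in
\[
 \bigcup_{f\in\mathcal F}\{m\langle f,g\rangle\ge\|f\|^2\},\qquad\text{and}\qquad\sum_{f\in\mathcal F}e^{-\|f\|^2/2}\le p .
\]

\begin{lemma}\label{rare}
\begin{enumerate}
\item A $p$-rare event has probability at most $p$.
\item If $f\ne0$ is supported in $S$ and $b>0$, then $\{|\langle f,g\rangle|>b\}$ is $2\exp(-m^2b^2/(2\|f\|^2))$-rare in $S$.
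\item Let two events be $p_i$-rare in $S_i$, $i=1,2$. Their union is $(p_1+p_2)$-rare in $S_1\cup S_2$. If $S_1\cap S_2=\emptyset$, their intersection is $p_1p_2$-rare in $S_1\cup S_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from Proposition~\ref{GD} and Markov's inequality. For (2), use the two functions $\pm mb\|f\|^{-2}f$. For (3), use the union of the two families, respectively the family of all sums $f_1+f_2$.
\end{proof}

A rectangle is the product of an interval of columns and an interval of rows. For $\lambda\ge1$, we say that $(\mathrm R_\lambda)$ holds in $S$ if
\[
 \Bigl|\sum_{x\in Q}g(x)\Bigr|\le\lambda|Q|^{1/2}\qquad\text{for every rectangle }Q\subset S .
\]
In that case, for any vertical segment in $S$ with endpoints $(t,y)$ and $(t,y')$, and of length $d$,
\begin{equation}\label{holder}
 |U(t,y)-U(t,y')|\le\lambda d^{1/2}.
\end{equation}
Let $\Omega_N$ be the event that $(\mathrm R_\lambda)$ holds in $\Z\times\Z_N$ with $\lambda=N^{1/200}$. It suffices to check the rectangles in $\Lambda_N$, so Lemma~\ref{rare} gives
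\begin{equation}\label{omega}
 \mu_N(\Omega_N^c)\le2N^4\exp(-m^2N^{1/100}/2).
\end{equation}

\section{The proof of Theorem~\ref{main}}
In this section we work under Assumption~\ref{ass}, and we write $J=\log\varepsilon$.

\subsection{A priori bounds for the position of the line}
\begin{prop}\label{apriori}
We have $\mu_N\bigl(N/2<\zeta_{\max}\le(1-\kappa)N\bigr)\to1$.
\end{prop}
\begin{proof}
We first bound $Z_N$ from below. Pin all the sites with $t\le K=\lceil3N/4\rceil$. On the other sites take $\phi=h+\psi$, where $h$ is linear in $t$ from $0$ at column $K$ to $mN$ at column $N$, and $\psi(x)\in[0,1]$. Since $h$ is harmonic there, for large $N$ we have
\[
 H(\phi)=H(h)+H(\psi)\le\tfrac52m^2N^2+N^2 .
\]
Thus $Z_N\ge\exp\{N^2(\frac34J-\frac52m^2-1)\}$.

For upper bounds we keep only the bond from each unpinned site to its left neighbor. For a fixed pinned set and $\theta>0$, the integral of $e^{-\theta H}$ is then at most $(2\pi/\theta)^{1/2}$ per unpinned site. Using $J\ge20m^2$ and $m\ge2$, we obtain
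\begin{align*}
 \mu_N(|\cA|\le N^2/2)&\le Z_N^{-1}2^{N^2}(2\pi\varepsilon)^{N^2/2}\le e^{-N^2},\\
 \mu_N(H(\phi)\ge2JN^2)&\le Z_N^{-1}e^{-JN^2}(\varepsilon+\sqrt{4\pi})^{N^2}\le e^{-N^2}.
\end{align*}

Assume that neither of these events occurs, and that $\Omega_N$ does. Then $\zeta_{\max}>N/2$. The column $\zeta_{\max}$ contains a pinned site, so \eqref{holder} gives $U(\zeta_{\max},y)\le N^{0.505}\le N/4$ for all $y$. The function $mU$ minimizes $H$ among the functions which vanish on $\cA$ and satisfy \eqref{bc}. By Schwarz's inequality in each row,
\[
 2JN^2\ge H(\phi)\ge H(mU)\ge\frac{m^2N^3}{4(N-\zeta_{\max})}.
\]
Hence $N-\zeta_{\max}\ge\kappa N$, and \eqref{omega} completes the proof.
\end{proof}

Let $G_N$ be the event that $\zeta_{\max}\le(1-\kappa)N$ and that \eqref{tail} holds for some integer $k_*\in[N/3,\zeta_{\max}]$. Theorem~\ref{flat} and Proposition~\ref{apriori} give $\mu_N(G_N)\to1$. On $G_N$, the integer $k_*$ is the value of $\zeta$ in at least three quarters of the rows, so it is unique. Both $G_N$ and $k_*$ depend only on $\cA$ and are invariant under vertical shifts. Therefore
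\begin{equation}\label{one-row}
 \mu_N\bigl(G_N,\ D_{k_*}(y)>r\bigr)\le(2+r)^{-\alpha}\qquad\text{for every }y .
\end{equation}
The case $r=0$ of \eqref{tail} and \eqref{one-row} proves part (1) of Theorem~\ref{main}.

\subsection{Construction of the Gibbs measure}
Let $\tau_k\phi(t,y)=\phi(k+t,y)$, extended periodically in $y$ and by zero where it is undefined. Let $\nu_N$ be the law of $\tau_{k_*}\phi$ under $\mu_N(\cdot\,|\,G_N)$.

We first prove tightness. On $G_N$, the average of $D_{k_*}$ over the rows is at most $\int_0^\infty(2+r)^{-\alpha}dr\le1$. Let $\bar v(t)=N^{-1}\sum_yU(t,y)$, so that $\bar v(k_*)\le1$. Since $U$ is subharmonic, $\bar v$ is convex on $[0,N]$. It is nonnegative and vanishes at $0$, so it is nondecreasing. It is affine on $[\zeta_{\max},N]$, with slope at most $1/\kappa$. Hence $\bar v(k_*+t)\le1+|t|/\kappa$. We also have
\[
 \dist((k_*+t,y),\cA_0)\le|t|+D_{k_*}(y).
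\]
By \eqref{var} and the vertical shift invariance,
\begin{equation}\label{moment}
 E^{\nu_N}|\phi(t,y)|\le m(1+|t|/\kappa)+(1+|t|)^{1/2}.
\end{equation}
So $\nu_N$ converges weakly along a subsequence. The limit $\mu$ is invariant under vertical shifts and satisfies \eqref{moment}.

Next we verify the Gibbs property. Fix a finite set $\Delta\subset\Z^2$ and a bounded measurable local function $F$. For an integer $k\in[N/3,(1-\kappa)N]$, let $G_{N,k}$ be the event that $\zeta(y)=k$ for more than $N/2$ of the rows which do not meet $\Delta$. These events are disjoint, and $G_{N,k}$ does not depend on the heights in $\Delta+(k,0)$. For large $N$, the set $\Delta+(k,0)$ lies in $\Lambda_N$, so
\[
 E[F\circ\tau_k;\,G_{N,k}]=E[(\gamma_\Delta F)\circ\tau_k;\,G_{N,k}].
\]
For large $N$, the event $G_{N,k_*}$ occurs on $G_N$. Summing over $k$ and using $\mu_N(G_N)\to1$, we get
\begin{equation}\label{almostDLR}
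 \nu_N(F)-\nu_N(\gamma_\Delta F)\to0 .
\end{equation}
If $F$ is continuous, so is $\gamma_\Delta F$, and we conclude that $\mu(F)=\mu(\gamma_\Delta F)$. Thus $\mu$ is a Gibbs measure.

If $F$ is only measurable but depends on the heights in $\Delta$ alone, then $\gamma_\Delta F$ is again continuous. Hence \eqref{almostDLR} gives $\nu_N(F)\to\mu(\gamma_\Delta F)=\mu(F)$ along the subsequence. We apply this to the two events
\[
 \{\phi(0,y)=0,\ \phi(t,y)\ne0\text{ for }0<t\le T\},\qquad
 \{\phi(t,y)=0\text{ for some }r<t\le T\}.
\]
Using \eqref{one-row} and letting $T\to\infty$, we obtain \eqref{gibbs-line}. Since $\mu(\zeta(0)=0)>1/2$, the horizontal translates of $\mu$ are distinct. This proves Theorem~\ref{main}. \qed

\section{Proof of Theorem~\ref{flat}}\label{sec-flat}
We average $U$ over a window of rows. To the right of all pinned sites in the window, this average is almost affine in $t$. We show by induction on the size of the window that the affine function vanishes close to an integer.

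\subsection{Averaged rows}
For a function $v$ on $\Z$ we write
\[
 v'(t)=v(t+1)-v(t),\qquad v''(t)=v(t+1)-2v(t)+v(t-1).
\]
From now on $H$ denotes an integer with $1\le H<N/10$. We use the probability weights $w_H(y)=H^{-2}(H-|y|)_+$, and put
\begin{align*}
 v_{H,y}(t)&=\sum_{z}w_H(z)U(t,y+z),\\
 e_{H,y}(t)&=-H^{-2}\{U(t,y+H)-2U(t,y)+U(t,y-H)\}.
\end{align*}
The harmonicity of $U$ and a summation by parts in $y$ give
\begin{equation}\label{harm}
 v_{H,y}''(t)=e_{H,y}(t)\qquad\text{if }\max_{|z|<H}\zeta(y+z)<t<N .
\end{equation}

Suppose that $(\mathrm R_\lambda)$ holds in a rectangle containing all the sites involved. The weight $w_H$ is an average of uniform weights on intervals of length $H$. Hence $|v_{H,y+1}(t)-v_{H,y}(t)|\le\lambda H^{-1/2}$, and
\begin{equation}\label{vert}
 |v_{H,y}(t)-v_{H,y'}(t)|\le\lambda H^{-1/2}|y-y'| .
\end{equation}
Summing \eqref{harm} over $t$, we also get
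\begin{equation}\label{slope}
 |v_{H,y}'(t_1)-v_{H,y}'(t_2)|\le2\lambda|t_1-t_2|^{1/2}H^{-3/2}
\end{equation}
whenever $\max_{|z|<H}\zeta(y+z)\le t_1,t_2<N$.

If $\ell$ divides $H$, then $w_H$ is piecewise linear with nodes in $\ell\Z$. This yields
\begin{equation}\label{refine}
 v_{H,y}=\sum_{|i\ell|<H}p_i\,v_{\ell,y+i\ell},\qquad
 p_i=\ell w_H(i\ell)\in[0,\ell/H],\qquad\sum_ip_i=1 .
\end{equation}

For a scale $\ell$ and a row $y$ we define
\begin{gather*}
 k_\ell(y)=\max_{|z|\le4\ell}\zeta(y+z),\qquad s_\ell(y)=v_{\ell,y}'(k_\ell(y)),\\
 a_{\ell,y}(t)=v_{\ell,y}(k_\ell(y))+s_\ell(y)\,(t-k_\ell(y)).
\end{gather*}
Thus $a_{\ell,y}$ is the tangent to the averaged row at the last pinned column nearby. The next lemma transfers information on the slope to a smaller scale.

\begin{lemma}\label{descent}
Let $\ell\le L$ and $\lambda\ge1$. Put $W=\lceil7\lambda\sqrt L\,\rceil$ and $\eta=\lambda(W/\ell)^{3/2}$, and assume that $W\le\ell/10$. Let $I$ be an interval of at most $9L$ rows, or let $I=\Z_N$ and $L=N$. Put $k=\max_I\zeta$. Assume that $k+\ell<N$ and that $(\mathrm R_\lambda)$ holds in $[k-\ell,k+\ell]\times I$. Assume also that some convex combination $v$ of the functions $U(\cdot,y)$, $y\in I$, satisfies
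\[
 |v(k+\ell)-v(k)-s\ell|\le2\lambda\qquad\text{with }s\ge3/4 .
\]
Let $y,y'$ be rows whose $4\ell$-neighborhoods are contained in $I$, and put
\[
 A_y(t)=v_{\ell,y}(k)+(t-k)\,v_{\ell,y}'(k).
\]
Then the following hold.
\begin{enumerate}
\item We have $k-W<k_\ell(y)\le k$ and $|s_\ell(y)-s|\le11\lambda\sqrt L/\ell$.
\item If $K\in\Z$ and $|a_{\ell,y}(K)|\le1/4$, then $k-2W\le K\le k$.
\item For $|t-k|\le2W$,
\[
 |A_y(t)-a_{\ell,y}(t)|\le C\eta,\qquad
 |A_y(t)-A_{y'}(t)|\le C\lambda\ell^{-1/2}|y-y'|+C\eta .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Clearly $k_\ell(y)\le k$. By \eqref{holder}, we have $|v_{\ell,y}-v|\le3\lambda\sqrt L$ at the columns $k$ and $k+\ell$. Since $U$ vanishes somewhere in $\{k\}\times I$, we also have $v_{\ell,y}(k)\le3\lambda\sqrt L$.

Let $t_1=\max\{k_\ell(y),k-W\}$. By \eqref{slope}, the slopes of $v_{\ell,y}$ on $[t_1,k+\ell]$ differ from each other by at most $3\lambda/\ell$. Their mean over $[k,k+\ell]$ is within $(6\lambda\sqrt L+2\lambda)/\ell$ of $s$. So they are all within $11\lambda\sqrt L/\ell<1/4$ of $s$, and in particular they are at least $1/2$. It follows that
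\[
 0\le v_{\ell,y}(t_1)\le3\lambda\sqrt L-(k-t_1)/2 .
\]
Hence $k-t_1\le6\lambda\sqrt L<W$, so $t_1=k_\ell(y)$. This proves (1).

The function $a_{\ell,y}$ has slope at least $1/2$, and its value at $k_\ell(y)$ lies in $[0,3\lambda\sqrt L]$. Under the assumption of (2) we therefore have
\[
 k_\ell(y)-6\lambda\sqrt L-\tfrac12\le K\le k_\ell(y)+\tfrac12 .
\]
Together with $k-k_\ell(y)\le6\lambda\sqrt L$, this gives (2).

By \eqref{slope}, the slopes of $v_{\ell,y}$ on $[k_\ell(y),k+W]$ differ by at most $3\eta/W$. Therefore, for $|t-k|\le2W$, both $a_{\ell,y}(t)$ and $A_y(t)$ are within $C\eta$ of the chord
\[
 v_{\ell,y}(k)+\frac{t-k}{W}\bigl(v_{\ell,y}(k+W)-v_{\ell,y}(k)\bigr).
\]
Applying \eqref{vert} to this expression, we obtain (3).
\end{proof}

\subsection{Good and bad points}
We fix a large absolute integer $n_0$ and define
\[
 n_{j+1}=\lceil7n_j/4\rceil,\qquad\ell_j=2^{n_j},\qquad\lambda_j=\ell_j^{1/200}.
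\]
Thus $\ell_j^{7/4}\le\ell_{j+1}\le2\ell_j^{7/4}$. Let $n$ be the largest index with $\ell_n\le N^{0.97}$. For large $N$ we have $\ell_n\ge N^{0.55}$. Only the levels $j\le n$ will be used. We abbreviate $k_{\ell_j},s_{\ell_j},a_{\ell_j,y}$ to $k_j,s_j,a_{j,y}$.

We now introduce a linear functional of $g$ which detects a step of the line. Fix $\vartheta\in C^2(\R)$ with $\vartheta=1$ on $(-\infty,1/2]$ and $\vartheta=0$ on $[3/4,\infty)$. For $j\ge1$, let $\cH_j$ be the set of powers of two in $[16\ell_{j-1},\ell_j/4]$. Then $|\cH_j|\ge c\log\ell_j$. For $H\in\cH_j$ and integers $k,K$ with $|K-k|\le\ell_{j-1}$, put $\chi(t)=(t-K)\vartheta((t-k)/H)$ and
\begin{align*}
 X_H(k,K,y)&=\sum_{t>k}\bigl\{\chi(t)e_{H,y}(t)-\chi''(t)v_{H,y}(t)\bigr\},\\
 Y_j(k,K,y)&=\sum_{H\in\cH_j}\bigl\{X_H(k,K,y+2H)-X_H(k,K,y-2H)\bigr\}.
\end{align*}

\begin{lemma}\label{functional}
\begin{enumerate}
\item If $\zeta(y+z)\le k$ for $|z|<H$, and $k+H<N$, then
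\[
 X_H(k,K,y)=v_{H,y}(k)+(K-k)\,v_{H,y}'(k).
\]
\item We have $Y_j(k,K,y)=\langle f,g\rangle$ for a deterministic function $f$. It is supported in the square of radius $\ell_j$ about $(k,y)$, and $\|f\|^2\le C|\cH_j|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $v=v_{H,y}$. In (1), we may replace $e_{H,y}$ by $v''$, thanks to \eqref{harm}. The sum then telescopes to $v(k)\chi(k+1)-\chi(k)v(k+1)$. Since $\chi(k)=k-K$ and $\chi(k+1)=k+1-K$, this is the stated expression.

For (2), note that $e_{H,y}(t)$ is a combination of values of $g(t,\cdot)$ with coefficients $\pm H^{-2}$. Likewise, $v_{H,y+2H}(t)-v_{H,y-2H}(t)$ is such a combination with coefficients in $[0,1]$. For $t>k$ we have $|\chi(t)|\le CH$ and $|\chi''(t)|\le C/H$. So the term of index $H$ in $Y_j$ equals $\langle f_H,g\rangle$, where $|f_H|\le C/H$ and $f_H$ is supported in $(k,k+H]\times[y-3H,y+3H]$. For $H'\le H$ this gives $|\langle f_H,f_{H'}\rangle|\le CH'/H$. Summing over both indices proves (2).
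\end{proof}

For $x\in\Z\times\Z_N$, let $B_j(x)$ be the square of radius $5\ell_j$ about $x$. We call $x$ \emph{$0$-good} if $|g|\le\ell_0^{-2}$ on $B_0(x)$. For $j\ge1$, we call $x$ \emph{$j$-good} if the following three conditions hold.
\begin{enumerate}
\item[(a)] $(\mathrm R_{\lambda_j})$ holds in $B_j(x)$.
\item[(b)] $|Y_j(k,K,y)|\le|\cH_j|/4$ whenever $(k,y)\in B_j(x)$ and $|K-k|\le\ell_{j-1}$.
\item[(c)] Any two $(j-1)$-bad points of $B_j(x)$ lie in rows at distance at most $12\ell_{j-1}$.
\end{enumerate}
Here a point is called $j$-bad if it is not $j$-good.

\begin{lemma}\label{badprob}
There are absolute constants $c_1>0$ and $m_0\ge2$ such that, for $m\ge m_0$, we have $\gamma:=c_1m^2\ge160$, and the event that $x$ is $j$-bad is $\ell_j^{-\gamma}$-rare in the square of radius $6\ell_j$ about $x$.
\end{lemma}
\begin{proof}
We use Lemma~\ref{rare} throughout. For $j=0$, the event is rare with parameter $2(11\ell_0)^2\exp(-m^2\ell_0^{-4}/2)$. This is at most $\ell_0^{-\gamma}$ if $c_1$ is small and then $m_0$ is large.

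Let $j\ge1$, $L=\ell_j$ and $\ell=\ell_{j-1}$. The failure of (a) is rare with parameter $CL^4\exp(-m^2L^{1/100}/2)$. By Lemma~\ref{functional}, the failure of (b) is rare with parameter $CL^3\exp(-cm^2\log L)$. Each of these is at most $L^{-\gamma}/3$, uniformly in $j$, if $c_1$ is small and $m_0$ is large.

If (c) fails, there are two $(j-1)$-bad points in $B_j(x)$ whose squares of radius $6\ell$ are disjoint. By induction, this event is rare with parameter $CL^4\ell^{-2\gamma}$. Since $L\le\ell^{9/5}$, this is at most $CL^{4-10\gamma/9}\le L^{-\gamma}/3$. All the functions used are supported within distance $6L$ of $x$ in each coordinate.
\end{proof}

\subsection{The integer position at a good point}
This subsection is deterministic. We assume that $\zeta_{\max}\le N-N^{0.98}$, so the right boundary is never reached. Put
\[
 \sigma_j=\frac34+\sum_{i<j}\ell_i^{-1/10},\qquad
 \theta_j=\frac1{100}+\sum_{i<j}\ell_i^{-1/10}.
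\]
For large $n_0$ we have $\sigma_j\le0.76$ and $\theta_j\le1/50$ for all $j$. We say that the row $y$ is \emph{$j$-placed at $t$} if
\[
 |k_j(y)-t|\le\ell_j\qquad\text{and}\qquad s_j(y)\ge\sigma_j .
\]

\begin{prop}\label{integer}
Let $(t,y)$ be $j$-good, and let $y$ be $j$-placed at $t$. Then there is a unique integer $K_j(y)$ with
\[
 |a_{j,y}(K_j(y))|\le\theta_j .
\]
It has the following properties.
\begin{enumerate}
\item $K_j(y)=\zeta(y')$ for some row $y'$ with $|y'-y|\le2\ell_j$. If $j=0$, then $K_0(y)=\zeta(y)$.
\item If $j\ge1$, then $|K_j(y)-k_j(y)|\le\ell_{j-1}$, and $y$ is $(j-1)$-placed at $k_j(y)$.
\item If $j\ge1$ and the points $(k_j(y),y')$ are $(j-1)$-good for all $|y'-y|\le12\ell_{j-1}$, then $K_{j-1}(y)=K_j(y)$.
\end{enumerate}
\end{prop}
\begin{proof}
Uniqueness is clear, because the slope of $a_{j,y}$ is at least $3/4$. We prove the rest by induction on $j$. Write $k=k_j(y)$.

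Let $j=0$. The function $U(k,\cdot)$ vanishes at some row within $4\ell_0$ of $y$, so it is at most $8/\ell_0$ on all these rows. Hence $0\le a_{0,y}(k)\le8/\ell_0\le\theta_0$, and $K_0(y)=k$. Next, $v_{\ell_0,y}(k+1)\ge s_0(y)\ge3/4$, which gives $U(k+1,y)\ge1/2$. If $\zeta(y)<k$, then $U$ is harmonic at $(k,y)$, and
\[
 U(k,y)\ge\tfrac14U(k+1,y)\ge\tfrac18 .
\]
This is impossible for large $\ell_0$. Thus $\zeta(y)=k$.

Let $j\ge1$, $L=\ell_j$, $\ell=\ell_{j-1}$ and $\lambda=\lambda_j$. Define $W$ and $\eta$ as in Lemma~\ref{descent}. Since $\ell^{7/4}\le L\le2\ell^{7/4}$, each of the quantities
\begin{equation}\label{errors}
 W/\ell,\qquad\lambda\sqrt L/\ell,\qquad\eta,\qquad\lambda\ell^{-1/2},\qquad\lambda\ell^{3/2}/L
\end{equation}
is at most $C\ell^{-0.11}$. For large $n_0$, any of the absolute multiples of these quantities which appear below is therefore at most $\ell^{-1/10}/2$.

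We apply Lemma~\ref{descent} with $I=[y-4L,y+4L]$, $v=v_{L,y}$ and $s=s_j(y)$. Its assumptions follow from (a) and \eqref{slope}. It shows that every row $y'$ with $|y'-y|\le3L$ is $(j-1)$-placed at $k$.

Call such a row good if $(k,y')$ is $(j-1)$-good, and bad otherwise. For a good row, the induction hypothesis provides the integer $K(y')=K_{j-1}(y')$. By Lemma~\ref{descent},
\begin{equation}\label{child}
 k-2W\le K(y')\le k,\qquad|A_{y'}(K(y'))|\le\theta_{j-1}+C\eta\le1/10 .
\end{equation}
If $y'$ and $y'+1$ are both good, Lemma~\ref{descent}(3) gives $|a_{j-1,y'+1}(K(y'))|\le1/10$. Since the slope is at least $3/4$, this forces $K(y'+1)=K(y')$.

Suppose that there is a bad row $y_1$ with $|y_1-y|\le2L$. By (c), the intervals $[y-3L,y_1-12\ell)$ and $(y_1+12\ell,y+3L]$ consist of good rows. So $K(\cdot)$ takes constant values $K_-$ and $K_+$ on them. We claim that $K_-=K_+$.

Let $H\in\cH_j$. By Lemma~\ref{functional}(1) and \eqref{refine}, the number $X_H(k,K_-,y_1\pm2H)$ is a convex combination of values $A_{y'}(K_-)$. The rows $y'$ involved lie in the upper interval for the sign $+$, and in the lower interval for the sign $-$. In the lower interval, $|A_{y'}(K_-)|\le1/10$ by \eqref{child}. In the upper interval,
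\[
 |A_{y'}(K_-)-s_{j-1}(y')(K_--K_+)|\le\theta_{j-1}+C\eta\le1/10 .
\]
If $K_-\ne K_+$, then every term in $Y_j(k,K_-,y_1)$ has the sign of $K_--K_+$, and has modulus at least $3/4-1/5>1/4$. This contradicts (b), and the claim follows.

We have thus found an integer $K$ such that every row $y'$ with
\[
 |y'-y|\le2L\qquad\text{and}\qquad|y'-y_1|>12\ell
\]
is good and satisfies $K(y')=K$. If no row $y_1$ exists, the same is true without the second condition.

Every other row $y'$ with $|y'-y|\le L$ is within $25\ell$ of one of these rows. By Lemma~\ref{descent}(3), it satisfies $|A_{y'}(K)|\le C\lambda\sqrt\ell$. Now \eqref{refine} gives
\[
 a_{j,y}(K)=\sum_ip_iA_{y+i\ell}(K).
\]
At most $25$ of the rows $y+i\ell$ are within $12\ell$ of $y_1$, and each has weight at most $\ell/L$. Hence
\[
 |a_{j,y}(K)|\le\theta_{j-1}+C\eta+C\lambda\ell^{3/2}/L\le\theta_j .
\]
Thus $K_j(y)=K$.

Property (1) follows from the induction hypothesis at a good row within $L$ of $y$ with $K(y')=K$. Property (2) follows from \eqref{child} and $2W\le\ell$. Under the assumption of (3), either $y_1$ does not exist or $|y-y_1|>12\ell$. Hence $K(y)=K$.
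\end{proof}

\subsection{Proof of Theorem~\ref{flat}}
Let $m\ge m_0$, and let $N$ be large. We first describe an event of high probability.

For $j<n$, say that the row $y$ is \emph{$j$-spoiled for the column $k$} if the square of radius $12\ell_j$ about $(k,y)$ contains a $j$-bad point. Write $\ell=\ell_j$. By Lemma~\ref{badprob}, this event is $q$-rare in the square of radius $18\ell$, with $q=625\ell^{2-\gamma}$.

Suppose that at least $\ell^{-\gamma/20}N$ rows are $j$-spoiled for $k$. We can then choose
\[
 b=\lceil\ell^{-\gamma/20}N/(73\ell)\rceil
\]
of them at mutual distances larger than $36\ell$. By Lemma~\ref{rare}, the probability of this is at most
\[
 \binom Nb q^b\le\bigl(73e\,\ell^{1+\gamma/20}q\bigr)^b\le\ell^{-\gamma b/2}.
\]
This is at most $N^{-3}$ if $\ell^{\gamma/2}\ge N^3$. Otherwise $\ell^{1+\gamma/20}\le N^{0.36}$, so $b\ge\sqrt N$, and it is again at most $N^{-3}$.

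Together with \eqref{omega} and Lemma~\ref{badprob}, this shows that the following three statements hold simultaneously with probability at least $1-1/N$.
\begin{enumerate}
\item[(i)] The event $\Omega_N$ occurs.
\item[(ii)] Every point of $\{0,\dots,N\}\times\Z_N$ is $n$-good.
\item[(iii)] For every $k\in\{0,\dots,N\}$ and every $j<n$, at most $\ell_j^{-\gamma/20}N$ rows are $j$-spoiled for $k$.
\end{enumerate}
The uniformity in $k$ in (iii) will allow us to use the random column $k_*$. From now on we assume (i)--(iii) and $\zeta_{\max}\le N-N^{0.98}$.

We next define $k_*$. The average $\bar v$ of all the rows is affine on $[\zeta_{\max},N]$. We have $\bar v(N)=N$ and, by (i), $\bar v(\zeta_{\max})\le N^{0.505}$. So its slope is at least $0.99$. We apply Lemma~\ref{descent} with
\[
 I=\Z_N,\qquad L=N,\qquad\ell=\ell_n,\qquad\lambda=N^{1/200},\qquad v=\bar v .
\]
Since $\ell_n\ge N^{0.55}$, the first four quantities in \eqref{errors} tend to zero as $N\to\infty$. Hence every row is $n$-placed at $\zeta_{\max}$. By (ii) and Proposition~\ref{integer}, $K_n(y)$ is defined for every $y$. By Lemma~\ref{descent}(3), it takes the same value on adjacent rows. We denote this common value by $k_*$. Lemma~\ref{descent}(2) gives $\zeta_{\max}-N^{0.6}\le k_*\le\zeta_{\max}$, and $k_*\ge0$ because it is a value of $\zeta$.

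Now let $0\le j\le n$, and suppose that $y$ is not $i$-spoiled for $k_*$ for any $i$ with $j\le i<n$. We claim that there is a column $t_j$ such that
\begin{equation}\label{chain}
 (t_j,y)\text{ is $j$-good},\qquad y\text{ is $j$-placed at }t_j,\qquad K_j(y)=k_* .
\end{equation}
For $j=n$ we take $t_n=\zeta_{\max}$. Suppose that \eqref{chain} holds at a level $i>j$. By Proposition~\ref{integer}(2), we have $|k_i(y)-k_*|\le\ell_{i-1}$. Since $y$ is not $(i-1)$-spoiled, the assumption of Proposition~\ref{integer}(3) is satisfied. So \eqref{chain} holds at level $i-1$ with $t_{i-1}=k_i(y)$. This proves the claim.

If \eqref{chain} holds with $j=0$, then $\zeta(y)=k_*$, that is, $D_{k_*}(y)=0$. If it holds with $j\ge1$, then
\[
 \zeta(y)\le k_j(y)\le k_*+\ell_{j-1},
\]
and the column $k_*$ contains a point of $\cA_0$ within $2\ell_j$ of the row $y$. By (a) and \eqref{holder}, we also get $U(k_*,y)\le\lambda_j(2\ell_j)^{1/2}$. Hence $D_{k_*}(y)\le2\ell_j$.

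Consequently, a row with $D_{k_*}(y)>r$ is $j$-spoiled for $k_*$ for some $j<n$ with $2\ell_{j+1}>r$. Let $j_0$ be the smallest index with $2\ell_{j_0+1}>r$. Then $2+r\le\ell_{j_0}^2$, and (iii) gives
\[
 \#\{y;\ D_{k_*}(y)>r\}\le N\sum_{j\ge j_0}\ell_j^{-\gamma/20}\le N\ell_{j_0}^{-\gamma/40}\le N(2+r)^{-\gamma/80}.
\]
This is \eqref{tail} with $c_0=c_1/80$. The condition $\gamma\ge160$ gives $c_0m_0^2\ge2$. \qed

\end{document}
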